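\documentclass[a4paper,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=(\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Nb}{\overline{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\Cv}{\mathit{Cv}}
\newcommand{\PM}{\mathit{PM}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Spherical multipliers in higher rank]{Spherical multipliers and convolution operators on semisimple groups of higher rank}
\author{Claude}
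\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the $L^p$ spherical multipliers, $p\in(1,2)$, of a split adjoint semisimple group of arbitrary rank $\ell$ over a nonarchimedean local field. They are the Weyl-invariant bounded holomorphic functions on the Clerc--Stein tube whose boundary value over a vertex is an $L^p$ Fourier multiplier of $\ZZ^\ell$. This was known for trees. On every Riemannian symmetric space of the noncompact type we prove the same characterization up to a finite loss of derivatives, which is unavoidable, and with no loss for multipliers that are symbols at high frequency. We also show that, for all $p\in(1,\infty)$, every $L^p$ convolution operator on a semisimple group of rank two, such as $\mathrm{SL}_3(\RR)$, is a $p$-pseudomeasure. This appears to be the first answer to Herz's problem for groups without the approximation property. Both proofs rest on transference from a flat.
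\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a group of one of two kinds. In the \emph{real case}, $G$ is a noncompact connected semisimple Lie group with finite centre, and $K$ is a maximal compact subgroup. In the \emph{nonarchimedean case}, $G$ is the group of points of a split adjoint semisimple group, such as $\mathrm{PGL}_{\ell+1}$, over a nonarchimedean local field, and $K$ is the subgroup of integral points. Accordingly, $X=G/K$ is a symmetric space or a set of special vertices of an affine building.

We write $\ell$ for the rank of $X$, $\fa\cong\RR^\ell$ for a maximal flat, $W$ for the Weyl group, and $\rho\in\fa^*$ for the half-sum of the positive roots counted with multiplicity. We set $A=\fa$ in the real case, and we let $A\subset\fa$ be the cocharacter lattice in the nonarchimedean case.

For a locally compact group $\Gamma$, let $\Cv_p(\Gamma)$ be the space of \emph{convolutors}, that is, of bounded operators on $L^p(\Gamma)$ commuting with left translations. We identify them with their convolution kernels. The space of Fourier transforms of elements of $\Cv_p(A)$, with the same norm, is denoted by $\cM_p(A)$.

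Through the spherical transform, the $G$-invariant bounded operators on $L^2(X)$ correspond to the bounded $W$-invariant functions $m$ on the dual group $\widehat A$. If the operator $T_m$ corresponding to $m$ is bounded on $L^p(X)$, then $m$ is called an \emph{$L^p$ spherical multiplier}; we write $m\in\cM_p(X)$ and give $m$ the operator norm of $T_m$. As $\cM_p(X)=\cM_{p'}(X)$, it is enough to consider $p\in(1,2)$, and we put
\[
\delta=2/p-1 .
\]
Clerc and Stein \cite{CS} observed that an $L^p$ spherical multiplier extends to a bounded holomorphic function on the tube over the interior of the polytope $\conv(W\delta\rho)$. We are interested in its boundary value over a vertex,
\[
m_p(\lambda)=m(\lambda+i\delta\rho).
\]
To be precise, let $\check m$ be the inverse Fourier transform of $m$ on $A$. Then $m_p$ is the Fourier transform of the distribution $e^{\delta\rho}\check m$, and any hypothesis on $m_p$ includes the requirement that this distribution be tempered. By $W$-invariance, the boundedness of $m_p$ already implies that $m$ is bounded and holomorphic on the tube.

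The problem of describing $\cM_p(X)$ goes back to \cite{CS}. On symmetric spaces, sufficient conditions of Mikhlin type were found by Stanton and Tomas \cite{ST} in rank one and by Anker \cite{An} in general. Ionescu \cite{I1,I2} allowed $m_p$ to have a Mikhlin singularity at the origin, and Meda and Wr\'obel \cite{MW} obtained conditions of Marcinkiewicz type on products of rank one spaces. On homogeneous trees, Celotto, Meda and Wr\'obel \cite{CMW} gave a complete answer: $m\in\cM_p(X)$ if and only if $m_p\in\cM_p(\ZZ)$. Wr\'obel \cite{Wr} later proved a sufficient condition in terms of $\cM_p(\RR)$ on rank one symmetric spaces. To the best of our knowledge, no such characterization was available in higher rank. Our main result provides it.

\begin{theorem}\label{t:main}
Let $p\in(1,2)$, and let $m$ be a bounded $W$-invariant function on $\widehat A$.
\begin{enumerate}
\item\label{m:nec} If $m\in\cM_p(X)$, then $\|m_p\|_{\cM_p(A)}\le\|m\|_{\cM_p(X)}$.
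\item\label{m:disc} In the nonarchimedean case, $m\in\cM_p(X)$ if and only if $m_p\in\cM_p(A)$, and the two norms are equivalent.
\item\label{m:real} In the real case, there is an integer $L$, depending only on $G$, such that
\[
\|m\|_{\cM_p(X)}\le C_{G,p}\,\|(1+|\lambda|^2)^L\,m_p\|_{\cM_p(A)} .
\]
\end{enumerate}
\end{theorem}

Part \ref{m:nec} is a classical kind of transference (cf.\ \cite{CW,CMW}); what is new is the converse. In part \ref{m:real} one cannot take $L=0$, because of a local obstruction (see Remark \ref{r:loss}). When $m$ is regular at high frequency this obstruction disappears, and we again get a necessary and sufficient condition. Recall that a \emph{symbol of order $0$} is a smooth function whose derivatives of each order $j\ge0$ are $O((1+|\lambda|)^{-j})$.

\begin{corollary}\label{c:symbol}
In the real case, let $p$ and $m$ be as above, and assume that $m_p$ agrees with a symbol of order $0$ outside a compact set. Then $m\in\cM_p(X)$ if and only if $m_p\in\cM_p(A)$.
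\end{corollary}

The starting point of the proof is the argument of Levi, Martini, Santagati, Tabacco and Vallarino \cite{LMSTV} for the Riesz transform on a homogeneous tree. They lift functions to the product of the punctured boundary with $\ZZ$, where the predecessor operator $\Sigma$ becomes a translation. A series in the powers of $\Sigma$ and of $\Sigma^*$ is then bounded on $L^p$ as soon as its coefficients form a convolutor of $\ZZ$, even if they are not summable.

We lift functions on $X$ to the product of a horocycle with $A$, and we expand $T_m$ in wave operators indexed by the points $t$ of a Weyl chamber, with coefficients $e^{\delta\rho(t)}\check m(t)$. The lifted wave operator is the translation by $t$ composed with an operator $B_t$. The main point is that $B_t$ becomes independent of each coordinate of $t$ at an exponential rate as that coordinate grows, however close $t$ may be to the other walls (Proposition \ref{p:wave}). Summation by parts then leaves only true translations, to which transference applies. In particular, no asymptotic expansion of spherical functions along the walls is needed.

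Several ingredients come from earlier work. Transference on the Iwasawa group was applied to spherical multipliers in \cite{I1,I2}. The use of the support theorem for the Abel transform follows \cite{An}. Lemma \ref{l:trunc} is a multidimensional version of a truncation estimate in \cite{CMW}. The convergence of $B_t$ is akin to the scattering theory of \cite{Se}. We also mention that radial Schur multipliers on trees have recently been related to Fourier multipliers on the circle \cite{GPPW,Ar}.

\medskip

The same lifting gives information on convolutors with no symmetry. The space $\PM_p(\Gamma)$ of \emph{$p$-pseudomeasures} is the closure of $C_c(\Gamma)$ in $\Cv_p(\Gamma)$ for the weak-$*$ topology of $B(L^p)=(L^p\widehat\otimes L^{p'})^*$. A problem going back to Herz \cite{H2} asks whether $\Cv_p(\Gamma)=\PM_p(\Gamma)$ for every $\Gamma$ and every $p\in(1,\infty)$. For $p=2$ this is the commutation theorem for the group von Neumann algebra. For $p\ne2$ it is known for amenable groups \cite{H2}, for groups with the approximation property \cite{Co,DS}, and for groups with the $p$-analogue of that property \cite{Ve}. Simple Lie groups of rank at least two with finite centre have none of these properties \cite{LS,HL,Ve}, and as far as we are aware the problem was open for each of them, starting with $\mathrm{SL}_3(\RR)$.

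\begin{theorem}\label{t:herz}
Let $p\in(1,\infty)$.
\begin{enumerate}
\item\label{h:all} If $\max\{p,p'\}\ge\ell$, then $\Cv_p(G)=\PM_p(G)$. In particular, this equality holds for all $p\in(1,\infty)$ when $G$ has rank two.
\item\label{h:sph} In any rank, every $K$-bi-invariant element of $\Cv_p(G)$ lies in $\PM_p(G)$.
\end{enumerate}
\end{theorem}

We do not settle Herz's problem when $\max\{p,p'\}<\ell$, nor for lattices such as $\mathrm{SL}_3(\ZZ)$.

\medskip

Section \ref{s:prelim} contains the facts about $G$ that we need, stated so as to cover both cases. The lifting is set up in Section \ref{s:lift}. Theorem \ref{t:main} and Corollary \ref{c:symbol} are proved in Section \ref{s:mult}, and Theorem \ref{t:herz} in Section \ref{s:herz}.

\medskip

The letters $c$ and $C$ stand for positive constants, which may change from line to line, and $x\lesssim y$ means $x\le Cy$. Constants may depend on $G$, on $p$ and on fixed auxiliary functions. The indicator function of a set $E$ is $\one_E$.

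\section{Semisimple groups and the spherical transform}\label{s:prelim}

Propositions \ref{p:structure} and \ref{p:spherical} below are standard. We refer to \cite[Chapters I and IV]{He} and \cite{GV} for the real case, and to \cite{Ma,Ca,Pa,Wa} for the nonarchimedean case.

\subsection{Iwasawa and Cartan decompositions}

Let $\alpha_1,\dots,\alpha_\ell\in\fa^*$ be the simple roots. The simple reflections are $a\mapsto a-\alpha_i(a)\alpha_i^\vee$, where $\alpha_i^\vee\in\fa$. Let $\fa^+$ be the closed positive chamber and $A^+=A\cap\fa^+$. For $y,z\in\fa$ we write $y\le z$ if $z-y$ is a nonnegative combination of the $\alpha_i^\vee$. Every $y\in\fa^+$ satisfies $y\ge0$. Since $\rho(\alpha_i^\vee)>0$ for all $i$,
\begin{equation}\label{e:cone}
|y|\lesssim\rho(y)\qquad\forall y\ge0 .
\end{equation}

To $a\in A$ we associate an element $e^a\in G$. In the real case this is $\exp a$. In the nonarchimedean case it is the value of the cocharacter $a$ at the inverse of a uniformizer, and we scale roots and weights so that $e^a$ acts on a vector of weight $\nu$ by a scalar of absolute value $e^{\nu(a)}$.

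Fix nonzero $\omega_1,\dots,\omega_\ell\in A^+$ with $\alpha_j(\omega_i)=0$ for $j\ne i$. In the nonarchimedean case we take the fundamental coweights, which form a basis of $A$ because $G$ is adjoint. Let $\Lambda$ be the lattice of the points $n=\sum_i n_i\omega_i$ with $n_i\in\ZZ$, and set
\[
\Lambda^+=\Lambda\cap\fa^+,\qquad Q=A\cap\textstyle\sum_i[0,1)\,\omega_i .
\]
Each point of $A^+$ is uniquely the sum of a point of $Q$ and a point of $\Lambda^+$. In the nonarchimedean case $Q=\{0\}$, and integrals over $A$ are sums.

Let $N$ and $\Nb$ be the unipotent subgroups associated with the positive and the negative roots, and let $P$ be the normalizer of $N$. For $g\in G$ we write
\[
g\in\kappa(g)\,e^{H(g)}N,\qquad g\in Ke^{g^+}K,\qquad |g|=|g^+|,
\]
with $\kappa(g)\in K$, $H(g)\in A$ and $g^+\in A^+$; the element $\kappa(g)$ is determined modulo $K\cap N$. There is an involutive anti-automorphism $g\mapsto g^\top$ of $G$ which fixes each $e^a$, preserves $K$, and exchanges $N$ and $\Nb$. It leaves every $K$-bi-invariant function unchanged.

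\begin{prop}\label{p:structure}
Let $d\kappa$ be the Haar probability measure on $K$. The other Haar measures can be normalized so that the statements below are true.
\begin{enumerate}
\item\label{s:haar} There is a function $J$ on $A^+$, with $0\le J(t)\lesssim e^{2\rho(t)}$, such that
\[
\int_G u=\int_{\Nb}\int_A\int_K u(ve^a\kappa)\,e^{2\rho(a)}\,d\kappa\,da\,dv
=\int_{A^+}\int_{K\times K}u(\kappa e^t\kappa')\,J(t)\,d\kappa\,d\kappa'\,dt .
\]
\item\label{s:KN} There is $c_0>0$ such that, for all right $(K\cap P)$-invariant $\psi\in C(K)$,
\[
\int_K\psi(\kappa)\,d\kappa=c_0\int_{\Nb}\psi(\kappa(v))\,e^{-2\rho(H(v))}\,dv .
\]
\item\label{s:ineq} For $g,g'\in G$ and $v\in\Nb$, one has $|gg'|\le|g|+|g'|$, $|H(g)|\le|g|$, $H(g)\le g^+$ and $H(v)\ge0$.
\item\label{s:GK} $\int_{\Nb}e^{-(1+\varepsilon)\rho(H(v))}\,dv<\infty$ for every $\varepsilon>0$.
\end{enumerate}
\end{prop}

\subsection{Estimates for the Iwasawa projection}

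For $v\in\Nb$ and $t\in A$, put $v^t=e^tve^{-t}\in\Nb$.

\begin{lemma}\label{l:iwasawa}
For all $v\in\Nb$, $t\in A^+$ and $i=1,\dots,\ell$,
\begin{align}
H(e^t\kappa(v))&=t+H(v^t)-H(v),\label{e:cocycle}\\
|v|&\lesssim1+\rho(H(v)),\label{e:proper}\\
|H(v^{t+\omega_i})-H(v^t)|&\lesssim e^{-2\alpha_i(t)}\,e^{C\rho(H(v))}.\label{e:stab}
\end{align}
\end{lemma}
\begin{proof}
We have $\kappa(v)\in ve^{-H(v)}N$. Hence $e^t\kappa(v)\in v^te^{t-H(v)}N$, which gives \eqref{e:cocycle}.

For \eqref{e:proper}, take a basis of the Lie algebra made of weight vectors: an orthonormal basis in the real case, and a Chevalley basis otherwise. Order it so that $\operatorname{Ad}N$ is upper and $\operatorname{Ad}\Nb$ is lower unitriangular. As $\kappa(v)\in ve^{-H(v)}N$, the matrix $\operatorname{Ad}v$ is the lower factor in the LU factorization of $\operatorname{Ad}\kappa(v)$, and the pivots are the eigenvalues of $\operatorname{Ad}e^{-H(v)}$. Each entry of $\operatorname{Ad}v$ on or below the diagonal is therefore a minor of $\operatorname{Ad}\kappa(v)$ divided by a product of pivots. These minors have absolute value at most $1$, so $\|\operatorname{Ad}v\|\lesssim e^{C|H(v)|}$. Since $|v|\lesssim1+\log\|\operatorname{Ad}v\|$, we conclude by \eqref{e:cone}.

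For \eqref{e:stab}, let $\pi$ be a finite-dimensional representation of $G$ with highest (restricted) weight $\mu$. We use a $K$-invariant norm which is the $\ell^2$-norm of the norms of the weight components in the real case, and their maximum in the nonarchimedean case. If $\xi$ is a unit vector of weight $\mu$, then $\|\pi(g)\xi\|=e^{\mu(H(g))}$. Let $\xi_\nu$ be the weight components of $\pi(v)\xi$, so that $\xi_\mu=\xi$. Then
\[
e^{2\mu(H(v^t))}=\sum_\nu e^{-2(\mu-\nu)(t)}\|\xi_\nu\|^2\ge1,
\]
with a maximum in place of the sum in the nonarchimedean case.

Each $\mu-\nu$ is a sum of simple roots. If $\alpha_i$ does not occur in it, then the corresponding term is the same for $t$ and for $t+\omega_i$. If $\alpha_i$ does occur, then both terms lie between $0$ and $e^{-2\alpha_i(t)}\|\xi_\nu\|^2$. The logarithm is $1$-Lipschitz on $[1,\infty)$, so
\[
2\,|\mu(H(v^{t+\omega_i})-H(v^t))|\le e^{-2\alpha_i(t)}e^{2\mu(H(v))}.
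\]
Applying this to $\ell$ linearly independent highest weights, and using \eqref{e:cone}, we get \eqref{e:stab}.
\end{proof}

\subsection{Spherical and Abel transforms}

The spherical functions are
\[
\varphi_\lambda(g)=\int_Ke^{(i\lambda-\rho)(H(g\kappa))}\,d\kappa,\qquad\lambda\in\fa^*+i\fa^* .
\]
The spherical transform and the Abel (or Satake) transform of a $K$-bi-invariant function $k$ are
\[
\tilde k(\lambda)=\int_Gk\,\varphi_{-\lambda},\qquad \cA k(a)=e^{\rho(a)}\int_{\Nb}k(ve^a)\,dv .
\]
They satisfy $\tilde k=\widehat{\cA k}$, where $\hat f(\lambda)=\int_Af(a)e^{-i\lambda(a)}\,da$. In the nonarchimedean case $\widehat A$ is a torus, a quotient of $\fa^*$, and $C_c^\infty$ means locally constant with compact support.

\begin{prop}\label{p:spherical}
Let $\bc$ denote the Harish-Chandra function.
\begin{enumerate}
\item\label{f:size} The function $\varphi_\lambda$ is $W$-invariant in $\lambda$. There is $d\ge0$ such that, for real $\lambda$,
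\[
|\varphi_\lambda(g)|\le\varphi_0(g)\lesssim(1+|g|)^de^{-\rho(g^+)} .
\]
\item\label{f:sym} For $x,y\in G$,
\[
\varphi_\lambda(xy)=\int_Ke^{(i\lambda-\rho)(H(x\kappa))}\,e^{-(i\lambda+\rho)(H(y^{-1}\kappa))}\,d\kappa .
\]
\item\label{f:inv} The transform $\cA$ is a bijection from $C_c^\infty(K\backslash G/K)$ onto $C_c^\infty(A)^W$, and
\[
k(g)=\int_{\widehat A}\tilde k(\lambda)\,\varphi_\lambda(g)\,\beta(\lambda)\,d\lambda,
\]
where $\beta(\lambda)$ is a constant multiple of $\bc(\lambda)^{-1}\bc(-\lambda)^{-1}$. The function $\beta$ is $W$-invariant, and it is holomorphic and polynomially bounded on a tube $|\operatorname{Im}\lambda|<\varepsilon_0$.
\item\label{f:supp} If $k\in C_c^\infty(K\backslash G/K)$, $t\in A^+$, and $\cA k$ is supported in $\conv(Wt)$, then $k(g)=0$ unless $g^+\le t$.
\end{enumerate}
\end{prop}

In the real case, part \ref{f:supp} is the Paley--Wiener theorem for $W$-invariant convex sets \cite{An,Op}; it follows from the contour shift in \cite[Chapter IV, \S7]{He}, performed in an arbitrary dominant direction. In the nonarchimedean case it is the triangularity of the Satake isomorphism.

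\section{Horocycles, disintegration and transference}\label{s:lift}

In this section and the next, $p\in(1,2)$. Consider the group $S=\Nb e^A$. In the coordinates $s=ve^a$, its right Haar measure is $dv\,da$ and its left Haar measure is $ds=e^{2\rho(a)}\,dv\,da$. Lebesgue spaces on $S$ refer to $ds$, and
\[
u*b(x)=\int_Su(y)\,b(y^{-1}x)\,dy=\int_{\Nb}\int_Au(x(ve^a)^{-1})\,b(ve^a)\,da\,dv .
\]

By Proposition \ref{p:structure} \ref{s:haar}, restriction to $S$ identifies $L^p(X)$ isometrically with the functions in $L^p(S)$ that are right-invariant under the compact group $S\cap K$. If $k$ is $K$-bi-invariant, this identification turns right convolution by $k$ on $G$ into right convolution by $k|_S$ on $S$. Hence right convolution by $k$ has the same norm on $L^p(G)$, $L^p(X)$ and $L^p(S)$. We denote this norm by $\|k\|_{\Cv_p}$.

For $t\in A$, and for functions $u$ and $b$ on $S$, define
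\[
U_tu(s)=e^{-2\rho(t)/p}\,u(se^{-t}),\qquad
[b]_p=\int_{\Nb}\int_A|b(ve^a)|\,e^{2\rho(a)/p}\,da\,dv .
\]
Part \ref{t:transf} of the next statement is the counterpart of the transference theorem in \cite[Section 3]{LMSTV}. Part \ref{t:young} is the estimate behind Herz's majorization principle \cite{H1}.

\begin{prop}\label{p:lift}
The operators $U_t$ form a group of isometries of $L^p(S)$, and $U_t(u*b)=u*U_tb$. Moreover:
\begin{enumerate}
\item\label{t:transf} for every finitely supported function $F$ on $\Lambda$, the operator $\sum_nF(n)U_n$ has norm at most $\|F\|_{\Cv_p(\Lambda)}$ on $L^p(S)$;
\item\label{t:young} $\|u*b\|_{L^p(S)}\le[b]_p\,\|u\|_{L^p(S)}$;
\item\label{t:abel} if $k\in L^p(K\backslash G/K)$, then $\cA|k|\in L^1(A)$ and $\|e^{\delta\rho}\cA k\|_{\Cv_p(A)}\le\|k\|_{\Cv_p}$.
\end{enumerate}
\end{prop}
\begin{proof}
The lifting $\Phi u(v,a)=e^{2\rho(a)/p}u(ve^a)$ is an isometry of $L^p(S)$ onto $L^p(\Nb\times A,dv\,da)$, and
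\[
\Phi U_tu(v,a)=\Phi u(v,a-t).
\]
So the $U_t$ form a group of isometries, and \ref{t:transf} follows by Fubini's theorem on $\Nb\times Q\times\Lambda$. The identity $U_t(u*b)=u*U_tb$ is clear from the definitions. Right translation by $(ve^a)^{-1}$ multiplies $L^p(S)$ norms by $e^{2\rho(a)/p}$, so \ref{t:young} is Minkowski's inequality.

We turn to \ref{t:abel}. As $p'>2$, we have $\varphi_0\in L^{p'}(G)$, whence $\int_A\cA|k|=\int_G|k|\varphi_0<\infty$. Given $\psi_1,\psi_2\in C_c(A)$ and a compact set $E\subset\Nb$ of positive measure, put
\[
u_1(ve^a)=\one_E(v)\,\psi_1(a)\,e^{-2\rho(a)/p},\qquad u_2(ve^a)=\one_E(v)\,\psi_2(a)\,e^{-2\rho(a)/p'} .
\]
Then $\|u_1\|_p\|u_2\|_{p'}=|E|\,\|\psi_1\|_p\|\psi_2\|_{p'}$. Also $\int_S(u_1*k)u_2=\iint u_1(y)k(s)u_2(ys)\,dy\,ds$, and this quantity divided by $|E|$ equals
\[
\int_A\int_A\int_{\Nb}\psi_1(t)\,\psi_2(t+a)\,\frac{|E\cap E(v^t)^{-1}|}{|E|}\,k(ve^a)\,e^{2\rho(a)/p}\,dv\,da\,dt .
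\]
Let $E$ run through a F\o lner sequence of the nilpotent group $\Nb$. By dominated convergence the last expression tends to $\int_A(\psi_1*(e^{\delta\rho}\cA k))\,\psi_2$, and \ref{t:abel} follows.
\end{proof}

\section{Boundedness results for spherical multipliers}\label{s:mult}

\subsection{Wave kernels in horocyclic coordinates}

In the nonarchimedean case, let $\eta=\one_{\{0\}}$. In the real case, fix an integer $M$ such that $|\beta(\lambda)|\lesssim(1+|\lambda|)^{M-\ell-2}$ for $|\operatorname{Im}\lambda|<\varepsilon_0$, and let $\eta$ be a radial function in $C_c^M(\fa)$. For $t\in A^+$ we define the \emph{wave kernel}
\begin{equation}\label{e:kt}
k_t(g)=|Wt|\int_{\widehat A}\hat\eta(\lambda)\,e^{-i\lambda(t)}\,\varphi_\lambda(g)\,\beta(\lambda)\,d\lambda,
\end{equation}
where $|Wt|$ is the cardinality of the orbit of $t$. By $W$-invariance, $k_t$ is the inverse Abel transform of $\sum_{t'\in Wt}\eta(\cdot-t')$.

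Choose $t_*\in A^+$ such that $\eta$ is supported in the interior of $\conv(Wt_*)$. Proposition \ref{p:spherical} gives, uniformly in $t$,
\begin{equation}\label{e:ktbounds}
|k_t(g)|\lesssim(1+|g|)^de^{-\rho(g^+)},\qquad k_t(g)=0\ \text{ unless }g^+\le t+t_* .
\end{equation}
In the real case, the second assertion is obtained by mollifying $\eta$ and passing to the limit in \eqref{e:kt}.

We now factor out a translation. Set $b_t(g)=e^{\rho(t)}k_t(ge^t)$, so that on $S$
\begin{equation}\label{e:factor}
k_t=e^{\delta\rho(t)}\,U_tb_t .
\end{equation}

\begin{prop}\label{p:wave}
For all $t\in A^+$ and $i=1,\dots,\ell$,
\[
[b_t]_p\lesssim(1+|t|)^d,\qquad [b_{t+\omega_i}-b_t]_p\lesssim(1+|t|)^d\,e^{-c\alpha_i(t)} .
\]
\end{prop}
\begin{proof}
We first prove that
\begin{equation}\label{e:tail}
|b_t(ve^a)|\,e^{2\rho(a)/p}\lesssim(1+|t|)^d\,e^{-(1+\delta/2)\rho(H(v))}\,e^{-c|a|} .
\end{equation}
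Suppose that $b_t(ve^a)\ne0$, and let
\[
g=ve^{a+t},\qquad y=t+t_*-g^+,\qquad z=g^+-t-a .
\]
By \eqref{e:ktbounds}, $y\ge0$; in particular $|g|\lesssim1+|t|$, by \eqref{e:cone}. Since $H(v)+a+t=H(g)\le g^+$, we also have $z\ge H(v)\ge0$. As $a=t_*-y-z$ and $2/p=1+\delta$, the size bound in \eqref{e:ktbounds} shows that the left-hand side of \eqref{e:tail} is at most a constant times
\[
(1+|t|)^de^{-\rho(z)+\delta\rho(a)}\lesssim(1+|t|)^d\,e^{-(1+\delta/2)\rho(z)}\,e^{-\delta\rho(y+z)/2}.
\]
Here $\rho(z)\ge\rho(H(v))$ and, by \eqref{e:cone}, $\rho(y+z)\ge c|t_*-a|$. This proves \eqref{e:tail}.

By Proposition \ref{p:structure} \ref{s:GK}, integration of \eqref{e:tail} gives the bound for $[b_t]_p$. It also gives the bound for the difference when $\alpha_i(t)=0$. Assume from now on that $\alpha_i(t)>0$. Then $t$ and $t+\omega_i$ lie on the same walls, so $|Wt|=|W(t+\omega_i)|$. We claim that
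\begin{equation}\label{e:local}
|b_{t+\omega_i}(g)-b_t(g)|\lesssim e^{C|g|}\,e^{-c\alpha_i(t)}\qquad\forall g\in G .
\end{equation}

Fix $\varepsilon\in(0,1)$ with $\varepsilon|\rho|<\varepsilon_0$. Shifting the contour in \eqref{e:kt}, we get
\begin{equation}\label{e:shift}
b_t(g)=|Wt|\int_{\widehat A-i\varepsilon\rho}\hat\eta(\lambda)\,\Psi_\lambda(g,t)\,\beta(\lambda)\,d\lambda,\qquad
\Psi_\lambda(g,t)=e^{(\rho-i\lambda)(t)}\varphi_\lambda(ge^t).
\end{equation}
On the new contour $\operatorname{Re}(i\lambda)=\varepsilon\rho$. Write $\varphi_\lambda(ge^t)=\varphi_\lambda(e^tg^\top)$, and apply in turn Proposition \ref{p:spherical} \ref{f:sym}, Proposition \ref{p:structure} \ref{s:KN} and \eqref{e:cocycle}. The result is
\[
\Psi_\lambda(g,t)=c_0\int_{\Nb}e^{(i\lambda-\rho)(H(v^t))}\,e^{-(i\lambda+\rho)(H(v))}\,e^{-(i\lambda+\rho)(H((g^\top)^{-1}\kappa(v)))}\,dv .
\]
The second factor of the integrand has modulus $e^{-(1+\varepsilon)\rho(H(v))}$, and the third is bounded by $e^{C|g|}$. Only the first depends on $t$.

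On the convex cone $\{y\ge0\}$, the function $y\mapsto e^{(i\lambda-\rho)(y)}$ is bounded by $1$ and has Lipschitz constant at most $C(1+|\lambda|)$. Hence, by \eqref{e:stab}, for every $\gamma\in(0,1]$,
\[
\bigl|e^{(i\lambda-\rho)(H(v^{t+\omega_i}))}-e^{(i\lambda-\rho)(H(v^t))}\bigr|
\lesssim(1+|\lambda|)\,e^{-2\gamma\alpha_i(t)}\,e^{C\gamma\rho(H(v))}.
\]
We choose $\gamma$ with $C\gamma\le\varepsilon/2$ and integrate in $v$, using Proposition \ref{p:structure} \ref{s:GK}. This gives
\[
|\Psi_\lambda(g,t+\omega_i)-\Psi_\lambda(g,t)|\lesssim(1+|\lambda|)\,e^{C|g|}\,e^{-2\gamma\alpha_i(t)} .
\]
Since $(1+|\lambda|)\,|\hat\eta(\lambda)\beta(\lambda)|$ is integrable on the contour in \eqref{e:shift}, the claim \eqref{e:local} follows.

By \eqref{e:local} and \eqref{e:proper},
\[
|(b_{t+\omega_i}-b_t)(ve^a)|\,e^{2\rho(a)/p}\lesssim e^{C(\rho(H(v))+|a|)}\,e^{-c\alpha_i(t)} .
\]
The left-hand side also obeys the bound in \eqref{e:tail}. Take a geometric mean of the two bounds, giving a sufficiently small weight to the one just displayed. With a smaller $c$, we obtain the majorant
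\[
C(1+|t|)^d\,e^{-c\alpha_i(t)}\,e^{-(1+\delta/4)\rho(H(v))}\,e^{-c|a|},
\]
and integration over $\Nb\times A$ completes the proof.
\end{proof}

\subsection{Truncation of convolutors}

Multiplication by the indicator of a half-space does not preserve $\Cv_p(\Lambda)$. For the kernels that we need, the Weyl symmetry makes up for this. We say that a continuous $W$-invariant function $f$ on $A$ is \emph{admissible} if $F=e^{\delta\rho}f$ satisfies
\[
\|F(t+\cdot)\|_{\Cv_p(\Lambda)}\le1\qquad\forall t\in A .
\]
In this case $|F|\le1$, so $|f|\le e^{-\delta\rho}$ on $A^+$, and $f\in L^1(A)$.

\begin{lemma}\label{l:trunc}
If $f$ is admissible, then, for all $t_0\in Q$ and $r\in\Lambda^+$,
\[
\|\one_{r+\Lambda^+}\,F(t_0+\cdot)\|_{\Cv_p(\Lambda)}\lesssim(1+|r|)^\ell .
\]
\end{lemma}
\begin{proof}
Let $E_{i,j}$ denote multiplication by the indicator of $\{n\in\Lambda:n_i=j\}$. Multiplication by a character is an isometry of $\Cv_p(\Lambda)$, and $E_{i,j}$ is an average of unimodular multiples of such maps. Thus $E_{i,j}$ is a contraction of $\Cv_p(\Lambda)$.

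On the slice $n_i=j$, the number $\tau=\alpha_i(t_0+n)=\alpha_i(t_0)+j\alpha_i(\omega_i)$ is constant, and $\tau\alpha_i^\vee\in A$. The invariance of $f$ under the $i$th simple reflection shows that, on this slice,
\[
F(t_0+n)=e^{\delta\tau\rho(\alpha_i^\vee)}\,F(t_0-\tau\alpha_i^\vee+n).
\]
By admissibility, it follows that
\[
\|E_{i,j}F(t_0+\cdot)\|_{\Cv_p(\Lambda)}\lesssim\min\{1,e^{cj}\}\qquad\forall j\in\ZZ .
\]
The $E_{i,j}$ are commuting contractions. So, for any $I\subseteq\{1,\dots,\ell\}$ and $(j_i)\in\ZZ^I$,
\[
\Bigl\|\Bigl(\prod_{i\in I}E_{i,j_i}\Bigr)F(t_0+\cdot)\Bigr\|_{\Cv_p(\Lambda)}\lesssim\prod_{i\in I}\min\{1,e^{cj_i/\ell}\} .
\]
Finally, multiplication by $\one_{r+\Lambda^+}$ equals $\prod_{i=1}^\ell\bigl(1-\sum_{j<r_i}E_{i,j}\bigr)$. We expand this product and use the bound $\sum_{j<r_i}\min\{1,e^{cj/\ell}\}\lesssim1+r_i$.
\end{proof}

\subsection{Characterization of spherical multipliers}

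Summation by parts combines the last two results.

\begin{prop}\label{p:core}
If $f$ is admissible, then $\|\hat f\hat\eta\|_{\cM_p(X)}\lesssim1$, and the convolution kernel of $T_{\hat f\hat\eta}$ belongs to $\PM_p(G)$.
\end{prop}
\begin{proof}
We have $\hat f(\lambda)=\int_{A^+}f(t)\sum_{t'\in Wt}e^{-i\lambda(t')}\,dt$. By Fubini's theorem, the kernel in question is
\[
k=\int_{A^+}f(t)\,k_t\,dt .
\]
For a positive integer $R$, let $\sigma_R(n)=\prod_i(1-|n_i|/R)_+$, and put
\[
k^R=\int_Q\,\sum_{n\in\Lambda^+}\sigma_R(n)\,f(t_0+n)\,k_{t_0+n}\,dt_0 .
\]
By \eqref{e:ktbounds}, $k^R\in C_c(K\backslash G/K)$ and $k^R\to k$ uniformly. Both assertions will therefore follow if we show that $\|k^R\|_{\Cv_p}\lesssim1$ uniformly in $R$. Indeed, the corresponding operators then converge in the weak operator topology, which agrees with the weak-$*$ topology on bounded sets. It suffices to bound the integrand for each fixed $t_0\in Q$.

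For $n\in\Lambda^+$ let $B_nu=u*b_{t_0+n}$, and set $B_n=0$ for $n\in\Lambda\setminus\Lambda^+$. Define the mixed differences
\[
D_r=\sum_{I\subseteq\{1,\dots,\ell\}}(-1)^{|I|}B_{r-\omega_I},\qquad\text{where }\ \omega_I=\sum_{i\in I}\omega_i,\quad r\in\Lambda^+ .
\]
Then $B_n$ is the sum of the $D_r$ over all $r\in\Lambda^+$ such that $n\in r+\Lambda^+$.

Let $r\ne0$, and pick $i$ so that $r_i$ is the largest coordinate of $r$. Pairing $I$ with $I\cup\{i\}$, we write $D_r$ as a signed sum of at most $2^{\ell-1}$ differences $B_{n+\omega_i}-B_n$, where $n\in\Lambda^+$, $n_i=r_i-1$ and $|n|\lesssim|r|$. Propositions \ref{p:wave} and \ref{p:lift} \ref{t:young} now give
\begin{equation}\label{e:Dr}
\|D_r\|_{L^p(S)\to L^p(S)}\lesssim(1+|r|)^d\,e^{-c|r|},
\end{equation}
and this also holds for $r=0$.

By \eqref{e:factor}, right convolution on $S$ by the integrand in the definition of $k^R$ is
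\[
U_{t_0}\sum_{n\in\Lambda^+}\sigma_R(n)F(t_0+n)\,U_nB_n
=U_{t_0}\sum_{r\in\Lambda^+}\Bigl(\sum_{n\in r+\Lambda^+}\sigma_R(n)F(t_0+n)\,U_n\Bigr)D_r ,
\]
where all sums are finite. The function $\sigma_R$ is positive definite and $\sigma_R(0)=1$, so multiplication by $\sigma_R$ is a contraction of $\Cv_p(\Lambda)$. By Proposition \ref{p:lift} \ref{t:transf} and Lemma \ref{l:trunc}, the operator in parentheses has norm at most $C(1+|r|)^\ell$. In view of \eqref{e:Dr}, the sum over $r$ is bounded uniformly in $R$ and $t_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
\ref{m:nec} Let $h\in C_c^\infty(K\backslash G/K)$ be a probability density, and let $k=T_mh$. Then $k\in L^p\cap L^2$ is $K$-bi-invariant and $u*k=T_m(u*h)$, so $\|k\|_{\Cv_p}\le\|m\|_{\cM_p(X)}$. By Proposition \ref{p:lift} \ref{t:abel},
\[
\|e^{\delta\rho}\cA k\|_{\Cv_p(A)}\le\|m\|_{\cM_p(X)} .
\]
The Fourier transform of $\cA k$ is $m\tilde h$. As the support of $h$ shrinks to $K$, the functions $\tilde h$ tend to $1$ pointwise and boundedly on $\widehat A$. Thus $\cA k\to\check m$ in the sense of distributions, and the bound passes to $e^{\delta\rho}\check m$.

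\ref{m:disc} Here $A=\Lambda$ and $\hat\eta=1$. If $\|m_p\|_{\cM_p(A)}\le1$, then $\check m$ is admissible, and Proposition \ref{p:core} gives $\|m\|_{\cM_p(X)}\lesssim1$. The converse is part \ref{m:nec}.

\ref{m:real} Let $\Delta$ be the Euclidean Laplacian on $\fa$. Choose $L_0$ so large that $\Delta^{L_0}$ has a radial fundamental solution of class $C^M$. Cutting it off, we obtain radial functions $\eta_0,\eta_1\in C_c^M(\fa)$ such that $\eta_0+\Delta^{L_0}\eta_1$ is the Dirac mass at $0$. Consequently
\begin{equation}\label{e:param}
\check m=\sum_{j\in\{0,1\}^3}f_j*\eta_{j_3},\qquad
f_j=\bigl(\Delta^{(j_1+j_2+j_3)L_0}\check m\bigr)*\eta_{j_1}*\eta_{j_2}.
\end{equation}
Let $L=3L_0$, and assume that $\|(1+|\lambda|^2)^Lm_p\|_{\cM_p(A)}\le1$. Each $f_j$ is $W$-invariant, and
\[
e^{\delta\rho}f_j=\Xi*\zeta_1*\zeta_2,\qquad \Xi=e^{\delta\rho}\Delta^{(j_1+j_2+j_3)L_0}\check m,\quad \zeta_1=e^{\delta\rho}\eta_{j_1},\quad\zeta_2=e^{\delta\rho}\eta_{j_2}.
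\]
The Fourier transform of $\Xi$ is $m_p$ times a polynomial of degree at most $2L$. So $\|\Xi\|_{\Cv_p(A)}\lesssim1$ by Mikhlin's theorem; in particular $f_j$ is continuous.

For $t\in A$, convolution on $\Lambda$ by $(e^{\delta\rho}f_j)(t+\cdot)$ is the composition of the three maps
\[
x\mapsto\sum_{n\in\Lambda}x(n)\,\zeta_1(\cdot-n),\qquad u\mapsto\Xi*u,\qquad u\mapsto(u*\zeta_2)(t+\cdot)|_\Lambda .
\]
They are bounded, uniformly in $t$, from $\ell^p(\Lambda)$ to $L^p(A)$, on $L^p(A)$, and from $L^p(A)$ to $\ell^p(\Lambda)$ respectively. Hence $f_j/C$ is admissible, and Proposition \ref{p:core}, with $\eta=\eta_{j_3}$, applies to each term of \eqref{e:param}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:symbol}]
Necessity is Theorem \ref{t:main} \ref{m:nec}. For sufficiency we use Anker's theorem \cite{An} in the following weak form: a $W$-invariant entire function belongs to $\cM_p(X)$ if its restrictions to the planes $\fa^*+i\xi$ are symbols of order $0$, locally uniformly in $\xi\in\fa^*$.

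Assume that $m_p\in\cM_p(A)$. Write $e^{\delta\rho}\check m=F_1+F_2$, where $\hat F_1$ is a symbol of order $0$ and $\hat F_2$ has compact support. By Mikhlin's theorem $F_1\in\Cv_p(A)$, so $F_2\in\Cv_p(A)$. It follows that $F_2$ is smooth and that all its derivatives lie in $\Cv_p(A)$.

Let $\chi\in C_c^\infty(\fa)$ be radial and equal to $1$ near $0$. Split $m=m'+m''$, where $m'$ is the Fourier transform of $\chi\check m$. Then $m'(\cdot+i\xi)$ is the Fourier transform of $\chi e^{\xi-\delta\rho}(F_1+F_2)$. It is the sum of a Schwartz function and of the convolution of $\hat F_1$ with a Schwartz function, with bounds locally uniform in $\xi$. Thus $m'\in\cM_p(X)$ by Anker's theorem.

On the other hand, $m''_p$ is the Fourier transform of $(1-\chi)F_1-\chi F_2+F_2$, and the first two terms are Schwartz functions. All derivatives of this sum therefore lie in $\Cv_p(A)$, and $m''\in\cM_p(X)$ by Theorem \ref{t:main} \ref{m:real}.
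\end{proof}

\begin{remark}\label{r:example}
Theorem \ref{t:main} allows singularities of Marcinkiewicz type on irreducible symmetric spaces. For instance, given $\gamma_1,\dots,\gamma_\ell\in\RR\setminus\{0\}$, let
\[
m(\lambda)=e^{-\langle\lambda,\lambda\rangle}\prod_{j=1}^\ell\ \prod_{\omega\in W\omega_j}\bigl(\delta\rho(\omega_j)+i\lambda(\omega)\bigr)^{i\gamma_j}.
\]
Then $m_p$ is a Schwartz function times a product of one-dimensional Mikhlin multipliers, so $m\in\cM_p(X)$. Yet $m_p$ is discontinuous along each of the hyperplanes $\lambda(\omega_j)=0$.
\end{remark}

\begin{remark}\label{r:loss}
In real rank one, let $m(\lambda)=\cos\lambda(t)$ with $t\ne0$. Then $m_p$ is the Fourier transform of a finite measure. However, $T_m$ is a wave propagator on a manifold of dimension at least two, and it is well known that such an operator is unbounded on $L^p$ for $p\ne2$. So some loss in Theorem \ref{t:main} \ref{m:real} is necessary. We make no claim about its optimal size.
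\end{remark}

\section{Convolutors and pseudomeasures}\label{s:herz}

To approximate a convolutor by compactly supported ones, it is natural to cut off its kernel in the Cartan variable $g^+$, but it is not clear that this preserves boundedness. A cutoff in the flat coordinate of $\Nb\times A$ does preserve boundedness, although it destroys invariance. We show that the difference of the two cutoffs can be estimated without any cancellation.

\begin{prop}\label{p:cutoff}
Let $p\in(1,2)$ and $\chi\in C_c^\infty(\fa)$. Let $k\in\Cv_p(G)$ be a continuous function, and assume that $|k|\le k^\sharp$ for some $k^\sharp\in L^p(K\backslash G/K)$. Then, for all $R\ge1$, the function $k_R(g)=\chi(g^+/R)\,k(g)$ satisfies
\[
\|k_R\|_{\Cv_p(G)}\lesssim\|k\|_{\Cv_p(G)}+R^{\ell/p'-1}\,\|k^\sharp\|_{L^p(G)} .
\]
\end{prop}
\begin{proof}
Define $\bar H:G\to A$ by $x\in\Nb e^{\bar H(x)}K$, that is, $\bar H(x)=H(x^\top)$. Let $T$ be right convolution by $k$, and let $T_R$ be the operator with integral kernel
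\[
\chi\bigl((\bar H(x)-\bar H(y))/R\bigr)\,k(y^{-1}x).
\]
By Fourier inversion on $\fa$, $T_R$ is the integral, against a finite measure in $\xi\in\fa^*$ independent of $R$, of the operators $e^{i\xi(\bar H)/R}\,T\,e^{-i\xi(\bar H)/R}$. Thus $\|T_R\|\lesssim\|T\|$ on $L^p(G)$.

The difference between right convolution by $k_R$ and $T_R$ has an integral kernel dominated by
\[
\bigl|\chi((y^{-1}x)^+/R)-\chi((\bar H(x)-\bar H(y))/R)\bigr|\,k^\sharp(y^{-1}x).
\]
This expression is right $K$-invariant in $x$ and in $y$. For $x,y\in S$ it equals $b(y^{-1}x)$, where
\[
b(g)=|\chi(g^+/R)-\chi(\bar H(g)/R)|\,k^\sharp(g).
\]
By Proposition \ref{p:lift} \ref{t:young}, it remains to estimate $[b]_p$. The two formulas in Proposition \ref{p:structure} \ref{s:haar} give
\begin{equation}\label{e:polar}
[b]_p=\int_Gb(g)\,e^{-2\rho(\bar H(g))/p'}\,dg=\int_{A^+}k^\sharp(e^t)\,\Theta(t)\,J(t)\,dt,
\end{equation}
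where
\[
\Theta(t)=\int_K|\chi(t/R)-\chi(H(e^t\kappa)/R)|\,e^{-2\rho(H(e^t\kappa))/p'}\,d\kappa .
\]

For $v\in\Nb$, write $H(e^t\kappa(v))=t-z$. By \eqref{e:cocycle} and Proposition \ref{p:structure} \ref{s:ineq}, we have $0\le z\le H(v)$, and so $|z|\lesssim\rho(H(v))$. By the mean value theorem and the rapid decay of $\nabla\chi$,
\[
|\chi(t/R)-\chi((t-z)/R)|\lesssim R^{-1}(1+|z|)^{\ell+1}(1+|t|/R)^{-\ell}.
\]
Proposition \ref{p:structure} \ref{s:KN} therefore yields
\[
\Theta(t)\lesssim\frac{e^{-2\rho(t)/p'}}{R\,(1+|t|/R)^\ell}\int_{\Nb}(1+\rho(H(v)))^{\ell+1}\,e^{-2\rho(H(v))/p}\,dv .
\]
The last integral is finite, because $2/p>1$. Since $J(t)\lesssim e^{2\rho(t)}$, H\"older's inequality in \eqref{e:polar} gives
\[
[b]_p\lesssim R^{-1}\,\|k^\sharp\|_{L^p(G)}\Bigl(\int_{A^+}(1+|t|/R)^{-\ell p'}\,dt\Bigr)^{1/p'}\lesssim R^{\ell/p'-1}\,\|k^\sharp\|_{L^p(G)}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:herz}]
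The case $p=2$ is classical. Taking adjoints is a weak-$*$ homeomorphism from $\Cv_p(G)$ onto $\Cv_{p'}(G)$, and it preserves $C_c(G)$ and $K$-bi-invariance. So we may assume that $p\in(1,2)$.

\ref{h:all} Let $T\in\Cv_p(G)$, and let $h\in C_c(G)$ be a probability density. Since $T$ commutes with left translations,
\[
T(u*h*h)*h=u*k\qquad\forall u\in C_c(G),\qquad\text{where }k=h*(Th)*h .
\]
The function $k$ is continuous, and $\|k\|_{\Cv_p(G)}\le\|T\|$. As $h$ runs through an approximate identity, these operators converge strongly to $T$. It therefore suffices to prove that $k\in\PM_p(G)$.

Let $\Omega=K(\operatorname{supp}h)K$. Then $|k|$ is dominated by
\[
k^\sharp=\|h\|_\infty^2\,\one_\Omega*|Th|*\one_\Omega .
\]
This function is $K$-bi-invariant, and it lies in $L^p(G)$ because $Th\in L^p(G)$ and $G$ is unimodular. Apply Proposition \ref{p:cutoff} with $\chi(0)=1$. As $p'\ge\ell$, the functions $k_R\in C_c(G)$ are bounded in $\Cv_p(G)$. They tend to $k$ locally uniformly as $R\to\infty$, hence also in the weak-$*$ topology.

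\ref{h:sph} A $K$-bi-invariant element of $\Cv_p(G)$ is the kernel of $T_m$ for some $m\in\cM_p(X)$, and $m_p\in\cM_p(A)$ by Theorem \ref{t:main} \ref{m:nec}. In the nonarchimedean case, Proposition \ref{p:core} applies directly to a multiple of $\check m$.

In the real case, let $h\in C_c^\infty(K\backslash G/K)$ be a probability density. Then $(m\tilde h)_p$ is $m_p$ times a Schwartz function, so $(1+|\lambda|^2)^L(m\tilde h)_p\in\cM_p(A)$. By the decomposition \eqref{e:param} for $m\tilde h$ and Proposition \ref{p:core}, the kernel of $T_{m\tilde h}$ lies in $\PM_p(G)$. As the support of $h$ shrinks to $K$, the operators $T_{m\tilde h}$ converge to $T_m$ strongly and boundedly, and the result follows.
\end{proof}

\begin{remark}
Theorem \ref{t:herz} is consistent with the failure of the approximation property. The cutoffs $g\mapsto\chi(g^+/R)$ are not claimed to act uniformly on all of $\Cv_p(G)$, but only on kernels with a $K$-bi-invariant majorant in $L^p(G)$. Such a majorant is produced by smoothing, a step that has no analogue on a lattice of $G$.
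\end{remark}

\begin{thebibliography}{99}

\bibitem{An} J.-Ph. Anker, \emph{$L_p$ Fourier multipliers on Riemannian symmetric spaces of the noncompact type}, Ann. of Math. (2) \textbf{132} (1990), 597--628.

\bibitem{Ar} C. Arhancet, \emph{Radial Schur multipliers on trees and quantitative Fourier--Schur separation}, arXiv:2610.30832.

\bibitem{Ca} P. Cartier, \emph{Representations of $\mathfrak p$-adic groups: a survey}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979, 111--155.

\bibitem{CMW} D. Celotto, S. Meda and B. Wr\'obel, \emph{$L^p$ spherical multipliers on homogeneous trees}, Studia Math. \textbf{247} (2019), 175--190.

\bibitem{CS} J.-L. Clerc and E. M. Stein, \emph{$L^p$-multipliers for noncompact symmetric spaces}, Proc. Nat. Acad. Sci. U.S.A. \textbf{71} (1974), 3911--3912.

\bibitem{CW} R. R. Coifman and G. Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series in Mathematics 31, Amer. Math. Soc., 1977.

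\bibitem{Co} M. Cowling, \emph{The predual of the space of convolutors on a locally compact group}, Bull. Austral. Math. Soc. \textbf{57} (1998), 409--414.

\bibitem{DS} M. Daws and N. Spronk, \emph{On convoluters on $L^p$-spaces}, Studia Math. \textbf{245} (2019), 15--31.

\bibitem{GV} R. Gangolli and V. S. Varadarajan, \emph{Harmonic analysis of spherical functions on real reductive groups}, Springer, 1988.

\bibitem{GPPW} A. Gonz\'alez-P\'erez, J. Parcet, J. P\'erez Garc\'ia and S. Wang, \emph{Radial Schur multipliers on trees and the failure of Fourier--Schur transference}, arXiv:2610.15881.

\bibitem{HL} U. Haagerup and T. de Laat, \emph{Simple Lie groups without the approximation property}, Duke Math. J. \textbf{162} (2013), 925--964.

\bibitem{He} S. Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem{H1} C. Herz, \emph{Sur le ph\'enom\`ene de Kunze--Stein}, C. R. Acad. Sci. Paris S\'er. A \textbf{271} (1970), 491--493.

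\bibitem{H2} C. Herz, \emph{Harmonic synthesis for subgroups}, Ann. Inst. Fourier (Grenoble) \textbf{23} (1973), no.~3, 91--123.

\bibitem{I1} A. D. Ionescu, \emph{Singular integrals on symmetric spaces of real rank one}, Duke Math. J. \textbf{114} (2002), 101--122.

\bibitem{I2} A. D. Ionescu, \emph{Singular integrals on symmetric spaces, II}, Trans. Amer. Math. Soc. \textbf{355} (2003), 3359--3378.

\bibitem{LS} V. Lafforgue and M. de la Salle, \emph{Noncommutative $L^p$-spaces without the completely bounded approximation property}, Duke Math. J. \textbf{160} (2011), 71--116.

\bibitem{LMSTV} M. Levi, A. Martini, F. Santagati, A. Tabacco and M. Vallarino, \emph{Riesz transform for a flow Laplacian on homogeneous trees}, J. Fourier Anal. Appl. \textbf{29} (2023).

\bibitem{Ma} I. G. Macdonald, \emph{Spherical functions on a group of $p$-adic type}, Publ. Ramanujan Inst. 2, Madras, 1971.

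\bibitem{MW} S. Meda and B. Wr\'obel, \emph{Marcinkiewicz-type multipliers on products of noncompact symmetric spaces}, Studia Math. \textbf{260} (2021).

\bibitem{Op} E. M. Opdam, \emph{Harmonic analysis for certain representations of graded Hecke algebras}, Acta Math. \textbf{175} (1995), 75--121.

\bibitem{Pa} J. Parkinson, \emph{Spherical harmonic analysis on affine buildings}, Math. Z. \textbf{253} (2006), 571--606.

\bibitem{Se} M. A. Semenov-Tian-Shansky, \emph{Harmonic analysis on Riemannian symmetric spaces of negative curvature and scattering theory}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 562--592.

\bibitem{ST} R. J. Stanton and P. A. Tomas, \emph{Expansions for spherical functions on noncompact symmetric spaces}, Acta Math. \textbf{140} (1978), 251--276.

\bibitem{Ve} I. Vergara, \emph{The $p$-approximation property for simple Lie groups with finite center}, J. Funct. Anal. \textbf{273} (2017), 3463--3503.

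\bibitem{Wa} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu \textbf{2} (2003), 235--333.

\bibitem{Wr} B. Wr\'obel, \emph{Improved multiplier theorems on rank one noncompact symmetric spaces}, preprint, 2023.

\end{thebibliography}

\end{document}
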